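\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\BC{{\mathbf C}}
\def\BN{{\mathbf N}}
\def\BZ{{\mathbf Z}}
\def\CC{{\mathcal C}}
\def\CD{{\mathcal D}}
\def\CF{{\mathcal F}}
\def\CN{{\mathcal N}}
\def\CO{{\mathcal O}}
\def\CP{{\mathcal P}}
\def\CS{{\mathcal S}}
\def\Gm{{\mathfrak m}}
\def\GS{{\mathfrak S}}
\def\tF{{\tilde F}}
\def\tT{{\tilde T}}
\def\tX{{\tilde X}}
\def\ttau{{\tilde\tau}}
\def\Br{\operatorname{Br}}
\def\Cone{\operatorname{Cone}}
\def\End{\operatorname{End}}
\def\ev{\operatorname{ev}}
\def\Hilb{\operatorname{Hilb}}
\def\Hom{\operatorname{Hom}}
\def\Top{\operatorname{top}}
\def\tr{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Faithfulness of categorified Specht modules}
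\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Through the Hecke algebra, every partition $\lambda$ of $n$ gives an irreducible
representation of the braid group $\Br_n$. The question of their faithfulness
goes back to Jones \cite{Jo}. For $n\ge5$, none of them is known to be faithful,
and the Burau representation is known not to be (cf \cite{Bi}, and \cite{BBB}
for $n=4$).

Rouquier's $2$-braid group \cite{Rou} lifts each of these representations to an
action on a triangulated category $K^b(\CC_\lambda)$, where $\CC_\lambda$ is the
cell category of Soergel bimodules that categorifies the Specht module
$S^\lambda$ (cf \cite{KMS,MM}). Khovanov and Seidel \cite{KhSe} proved
faithfulness for $\lambda=(2,1^{n-2})$, and this gives Rouquier's faithfulness
conjecture in type $A$. The proofs for the other finite Coxeter groups
\cite{BrTh,Je} use the analogous cell. These arguments depend on the generators
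acting as twists along spherical objects, or a close variant, and this is
special to that cell.

\smallskip
Let $n\ge 5$. We determine the kernel of the categorical action for every
partition that is not a hook. Here, a braid is in the kernel when it acts by a
shift.
\begin{enumerate}
\item[(i)] If $\lambda$ is neither a hook nor a rectangle, the kernel is the
center of $\Br_n$.
\item[(ii)] For the same $\lambda$, the size of the minimal complex of a braid
on $\CC_\lambda$ is bounded below by a constant times its geometric
intersection number. In particular, it grows at least as fast as the powers of
the dilatation along the powers of a pseudo-Anosov braid.
\item[(iii)] If $\lambda$ is a rectangle with at least two rows and two columns,
the action is, up to shifts, a faithful action of the mapping class group of the
sphere with $n$ marked points.
\end{enumerate}
It follows that a finitary $2$-representation of Soergel bimodules detects all
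braids modulo the center as soon as its Grothendieck group contains one Specht
module as in (i). The method does not reach the $n-4$ hooks $(a,1^b)$ with
$a\ge3$ and $b\ge2$, and these cases are left open.

\smallskip
The proof uses the morphisms of the $2$-braid group, and not only its objects,
to compare different cells. It is guided by the picture of
Gorsky--Negu\c{t}--Rasmussen and Oblomkov--Rozansky \cite{GNR,ObRo}, in which
Rouquier complexes live over the Hilbert scheme of $n$ points in the plane. We
use none of their conjectures.

In \S\ref{cells}, we recall two theorems on morphisms from the unit to the full
twist, due to Elias--Hogancamp and Gorsky--Hogancamp. We deduce that the cell
$\lambda$ sits at the monomial ideal $I_\lambda$ of the Hilbert scheme.

In \S\ref{shears}, we lift the automorphisms $(x,y)\mapsto(x,y+f(x))$ of the
plane to functors commuting with all positive braids. These are a group version
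of the operators of Gorsky--Hogancamp--Mellit \cite{GHM}.

The partition $\nu=(n-1,1)$ is treated in \S\ref{base}, by reduction to the
theorem of Khovanov and Seidel. The main results are proved in \S\ref{main}: a
semicontinuity argument carries the lower bound from $\nu$ to every $\lambda$
such that $I_\lambda$ is a limit of transforms of $I_\nu$. In the Appendix
(\S\ref{limits}), we show that this holds for all partitions other than hooks
and rectangles.

\section{Cells and the full twist}
\label{cells}
\subsection{Cell categories}
\subsubsection{}
Let $n\ge3$ and $R=\BC[x_1,\ldots,x_n]$, with $x_i$ in degree $2$. We denote by
$\CS$ the category of Soergel bimodules for $\GS_n$ and by $B_w$ its self-dual
indecomposable objects. Tensor products over $R$ are written by juxtaposition.

By Soergel's theory \cite{Soe}, $\Hom(B_v,B_w)$ is a graded free $R$-module in
non-negative degrees. Its degree $0$ part is $\BC$ if $v=w$ and $0$ otherwise.
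Its degree $1$ part is non-zero if $v$ and $w$ are joined in the
Kazhdan--Lusztig graph.

Let $F_i$ be the complex $R\otimes_{R^{s_i}}R\xrightarrow{d}R$ in degrees $0$
and $1$, where $d$ is the multiplication. The assignment $\sigma_i\mapsto F_i$
extends to give an invertible object $F_\beta$ of $K^b(\CS)$ for every
$\beta\in\Br_n$ \cite{Rou}. Let $\pi=\pi_n=(\sigma_1\cdots\sigma_{n-1})^n$ be
the full twist, which generates the center of $\Br_n$. We put $T=F_\pi$.

\subsubsection{}
Let $w_\lambda$ be the longest element of the Young subgroup $\GS_\lambda$. An
element has {\em shape} $\lambda$ if it lies in the two-sided cell of
$w_\lambda$. Partitions are ordered by dominance. The sums of shifts of
bimodules $B_w$ of shape $\ge\lambda$ (resp. $>\lambda$) form a two-sided tensor
ideal $\CS_{\ge\lambda}$ (resp. $\CS_{>\lambda}$), stable under duality
(cf \cite{EH}, where partitions are transposed). We denote by $\CS_\lambda$ the
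additive quotient $\CS_{\ge\lambda}/\CS_{>\lambda}$.

Fix a left cell $L$ of shape $\lambda$. The $B_w$ with $w\in L$ span a full
subcategory $\CC_\lambda$ of $\CS_\lambda$, stable under left multiplication by
$\CS$. After forgetting the grading, its complexified Grothendieck group is
$S^\lambda$, and $F_i$ acts on it as $s_i$.

\subsubsection{}
A {\em periodic complex} is a $\BZ/2$-graded complex whose differential need not
be homogeneous for the internal grading. Let $\Top$ be the functor that forgets
the internal grading and kills the morphisms of positive degree between the
$B_w$. It takes values in a semisimple category. Given a bounded or periodic
complex $X$ over $\CS$, or over one of the subquotients considered below, we
define its {\em size} $|X|$ as the total length of the homology of $\Top X$. We
will use the following properties.
\begin{itemize}
\item The size is homotopy invariant, additive on direct sums and subadditive on
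cones.
\item It is upper semicontinuous when the differential depends algebraically on
a parameter.
\item If $X$ is bounded and graded, or if the morphism spaces of the category
are finite dimensional, then $X$ is homotopy equivalent to a complex with $|X|$
indecomposable summands (Gaussian elimination).
\end{itemize}

We put
$$\|\beta\|_\lambda=\sum_{w\in L}|F_\beta B_w|_{\CS_\lambda},$$
where the subscript means that only the terms of shape $\lambda$ are counted.

Given two functions of $\beta$, we write $a\lesssim b$ if $a\le Cb$ for a
constant $C$ independent of $\beta$. For a fixed braid $\gamma$, we have
$\|\beta\gamma\|_\lambda\lesssim\|\beta\|_\lambda$. Every right cell of shape
$\lambda$ meets $L$, so every $B_v$ of shape $\lambda$ is a summand of $B_wB$
for some $w\in L$ and $B\in\CS$. Hence
\begin{equation}
\label{anycell}
|F_\beta B_v|_{\CS_\lambda}\lesssim\|\beta\|_\lambda\quad
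\text{ for all $v$ of shape $\lambda$}.
\end{equation}
In particular, the choice of $L$ only affects $\|\beta\|_\lambda$ by a bounded
factor.

\subsection{Factorizations}
\subsubsection{}
We recall the $y$-ification of \cite{GH}, in a periodic form. On a bimodule,
$x_i$ denotes the left action and $x'_i$ the right action. Let
$y=(y_1,\ldots,y_n)$ be new variables.

A {\em factorization of type} $w\in\GS_n$ is a $\BZ/2$-graded Soergel bimodule
$X$ with an odd endomorphism $D(y)$, polynomial in $y$, such that
$$D(y)^2=\sum_j y_j(x_{w(j)}-x'_j).$$
Morphisms and homotopies between factorizations of the same type are polynomial
in $y$, and cones are defined as usual. If $X$ and $X'$ have types $v$ and $w$,
then $XX'$ is a factorization of type $vw$, with differential
$D(y_{w^{-1}(1)},\ldots,y_{w^{-1}(n)})\otimes1+1\otimes D'(y)$ and the usual
sign rule. Putting $y=0$ gives a periodic complex $X_0$.

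Let $\xi:R\to R\otimes_{R^{s_i}}R$ be the bimodule map
$1\mapsto x_i\otimes1-1\otimes x_{i+1}$. As operators on $F_i$, we have
\begin{equation}
\label{xi}
d\xi+\xi d=x_i-x'_{i+1}=x'_i-x_{i+1},\qquad \xi^2=0,\qquad (x_i-x'_i)\xi=0.
\end{equation}
So $\tF_i=(F_i,\,d+(y_{i+1}-y_i)\xi)$ is a factorization of type $s_i$. Given a
positive word $\beta$, we denote by $\tF_\beta$ the corresponding tensor
product. We put $\tT=\tF_\pi$.

\subsubsection{}
Let $A\subset R[y]$ be the space of alternating polynomials for the diagonal
action of $\GS_n$ and let $J$ be the ideal it generates. The following is the
Hochschild degree $0$ part of the computation of the homology of the full twist
in \cite{GH}.

\begin{thm}[Gorsky--Hogancamp]
\label{GH}
The factorization $\tT$ is invertible up to homotopy. The $R[y]$-module of
homotopy classes of morphisms $R\to\tT$ is even and isomorphic to $J$.
Polynomials homogeneous in both $x$ and $y$ correspond to morphisms homogeneous
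for the internal and homological gradings. Every morphism in $K^b(\CS)$ from a
shift of $R$ to $T$ comes from an element of $J$ by putting $y=0$.
\end{thm}

We represent the elements $s\in J$ by morphisms $s:R\to\tT$, in a $\BC$-linear
and homogeneous way. We also need the existence of the
``$\lambda$-equivalences'' of \cite{EH}.

\begin{thm}[Elias--Hogancamp]
\label{EH}
For every $\lambda$, there is a morphism $\alpha_\lambda$ from a shift of $R$ to
$T$ such that $\alpha_\lambda B_w$ is an isomorphism in $K^b(\CS_\lambda)$ for
all $w$ of shape $\lambda$.
\end{thm}

In particular, $\pi$ acts by a shift on $K^b(\CC_\lambda)$ and
$\|\beta\pi\|_\lambda=\|\beta\|_\lambda$.

\subsection{The point attached to a cell}
\subsubsection{}
Let $s\in J$ have the same bidegree as $\alpha_\lambda$. Then
$\alpha_\lambda^{-1}s$ is an endomorphism of degree $0$ of the identity functor
of $\CS_\lambda$, so it acts on each $B_w$ by a scalar.

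This scalar does not depend on $w$. Indeed, the endomorphism acts by the same
scalar on $B_w$ and on $B_wB$ for $B\in\CS$, so the scalar is constant on right
cells. A non-zero map $B_v\to B_w$ of degree $1$ does not factor through a sum
of other indecomposable bimodules, so it remains non-zero in $\CS_\lambda$. Left
cells are connected in the Kazhdan--Lusztig graph, so the scalar is also
constant on left cells.

We denote the scalar by $\chi_\lambda(s)$. Extending by $0$ in the other
bidegrees, we get a non-zero linear form $\chi_\lambda$ on $J$. If $s$ is
homogeneous and $\chi_\lambda(s)\ne0$, then
\begin{equation}
\label{push}
\Cone(s)_0\cdot K^b(\CS_{\ge\lambda})\subset K^b(\CS_{>\lambda}).
\end{equation}

\subsubsection{}
Let $\CO=\BC[x,y]$ be the ring of functions on the plane and $\Gm=(x,y)$. Let
$\Hilb^n$ be the variety of ideals of colength $n$ in $\CO$. We identify $A$
with $\Lambda^n\CO$. It has a basis consisting of the determinants
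$\Delta_D=\det(x_i^ay_i^b)_{i,\,(a,b)\in D}$, where $D$ runs over the subsets of
$\BN^2$ with $n$ elements. Given $I\in\Hilb^n$, we denote by $\ev_I$ the
projection from $A$ to the line $\Lambda^n(\CO/I)$.

We identify $\lambda$ with its diagram $\{(a,b)\mid a<\lambda_{b+1}\}$. Let
$I_\lambda$ be the ideal spanned by the monomials $x^ay^b$ with
$(a,b)\notin\lambda$. We have $\ev_{I_\lambda}(\Delta_D)\ne0$ if and only if
$D=\lambda$.

Let $U_\lambda\subset\Hilb^n$ be the open set where
$\ev_I(\Delta_\lambda)\ne0$. On $U_\lambda$, we have regular functions
$c_D(I)=\ev_I(\Delta_D)/\ev_I(\Delta_\lambda)$. We put
$s_D(I)=\Delta_D-c_D(I)\Delta_\lambda$, an element of $\ker\ev_I$.

Fix a finite set $\CD$ of subsets $D$ which contains all partitions of $n$ and
such that the $\Delta_D$ with $D\in\CD$ generate $J$. Let $N$ be the number of
partitions of $n$. For $I\in U_\lambda$, we define the factorization
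$$E_\lambda(I)=\Bigl(\bigotimes_{D\in\CD,\ D\ne\lambda}\Cone(s_D(I))
\Bigr)^{\otimes N},$$
with the factors in some fixed order. Its differential depends algebraically on
$I$. We put $Q_\lambda=E_\lambda(I_\lambda)_0$. This is an object of $K^b(\CS)$,
since the $s_D(I_\lambda)=\Delta_D$ are homogeneous.

\begin{lemma}
\label{nonzero}
The complex $Q_\lambda B_{w_\lambda}$ is not contractible.
\end{lemma}

\begin{proof}
For $t\in\BC$, let $p_t\in(\BC^2)^n$ be the list of the points $(ta,tb)$ with
$(a,b)\in\lambda$, read row by row. If $(a,b)\notin\lambda$, then
$$x(x-1)\cdots(x-a+1)\,y(y-1)\cdots(y-b+1)$$
vanishes on $\lambda$. So, as a function on $\lambda$, every monomial outside
$\lambda$ is a combination of monomials in $\lambda$ of smaller degree. It
follows that $\Delta_\lambda(p_1)\ne0$, and that $\Delta_D(p_1)=0$ if
$D\ne\lambda$ and $\deg\Delta_D\le\deg\Delta_\lambda$. Consequently, the ideal
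$I(t)$ of the points of $p_t$ lies in $U_\lambda$ for $t\ne0$, and $c_D(I(t))$
is a polynomial in $t$ vanishing at $0$ for $D\neq\lambda$. We put
$I(0)=I_\lambda$.

Up to a shift, $B_{w_\lambda}=R\otimes_{R^{\GS_\lambda}}R$. Let $X$ be a
factorization of type $1$. Specialize $y$ according to $p_t$. Then
$\sum y_jx_j$ is $\GS_\lambda$-invariant, so the differential has square zero on
the free $R$-module $\Hom(R,XB_{w_\lambda})$. Now specialize $x$ according to
$p_t$, and let $H_t(X)$ be the homology of the resulting finite dimensional
complex. We have $H_t(R)\ne0$.

Assume $t\ne0$ and let $s\in J$ vanish at $p_t$. In the module $J$, we have
$\Delta_\lambda\cdot s=s\cdot\Delta_\lambda$. Since
$\Delta_\lambda(p_t)\neq0$, the map $H_t(X)\to H_t(\tT X)$ induced by $s$ is
zero. So $H_t(X)\ne0$ implies $H_t(\Cone(s)X)\ne0$. We deduce that
$H_t(E_\lambda(I(t)))\ne0$ for $t\ne0$. By semicontinuity, this holds also for
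$t=0$.
\end{proof}

\begin{prop}
\label{point}
The restriction of $\chi_\lambda$ to $A$ has the same kernel as
$\ev_{I_\lambda}$.
\end{prop}

\begin{proof}
There is a partition $\mu\ge\lambda$ such that $\chi_\mu(\Delta_D)=0$ for all
$D\in\CD-\{\lambda\}$. Otherwise, $N$ applications of (\ref{push}) would give
$Q_\lambda B_{w_\lambda}\simeq0$.

The form $\chi_\mu$ is non-zero and vanishes on all $x_jJ$ and $y_jJ$, hence
$\chi_\mu(\Delta_\lambda)\ne0$. So $\mu$ determines $\lambda$. We get an
injective map $\lambda\mapsto\mu$ from a finite ordered set to itself with
$\mu\ge\lambda$, and such a map is the identity. The Proposition follows, since
$\CD$ can be chosen to contain any given $D$.
\end{proof}

\subsubsection{}
The complex $Q_\lambda$ sees only the cell $\lambda$.

\begin{prop}
\label{upper}
We have $|F_\beta Q_\lambda Q_\lambda|\lesssim\|\beta\|_\lambda$.
\end{prop}

\begin{proof}
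Put $Q=Q_\lambda$. For $\mu\ne\lambda$, each of the $N$ blocks of $Q$ has a
factor $\Cone(\Delta_\mu)_0$, and $\chi_\mu(\Delta_\mu)\ne0$. By (\ref{push}),
we have $Q\in K^b(\CS_{\ge\lambda})$ and $Q\cdot K^b(\CS_{>\lambda})=0$.

Let $B\in\CS_{>\lambda}$ and $X=BQ$. The dual $X^\vee$ lies in
$K^b(\CS_{>\lambda})$, hence $XX^\vee\simeq0$. Since $X$ is a summand of
$XX^\vee X$, we obtain $BQ\simeq0$.

Now, $Q$ is a fixed iterated cone of shifts of bimodules $B_v$ of shape
$\ge\lambda$. For each of them, only the terms of shape $\lambda$ in the minimal
complex of $F_\beta B_v$ contribute to $F_\beta B_vQ$. We conclude by
(\ref{anycell}).
\end{proof}

\section{Shears}
\label{shears}
\subsection{Construction}
Let $f\in x\BC[x]$ and let $V$ be a primitive of $f$. We put
$V[a,b]=(V(a)-V(b))/(a-b)$. This polynomial has no constant term and
$V[a,a]=f(a)$.

Let $X$ be a factorization of type $w$. We define $\phi(X)$ by making the
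substitution
$$y_j\mapsto y_j+V[x_{w(j)},x'_j]$$
in the differential. This adds $\sum_jV(x_j)-\sum_jV(x'_j)$ to its square, and
that polynomial acts by $0$ on Soergel bimodules. So $\phi(X)$ is again a
factorization of type $w$. The same substitution in morphisms and homotopies
makes $\phi=\phi_f$ a functor. It commutes with cones and has inverse
$\phi_{-f}$. Since $V[a,b]$ has no constant term, we have
\begin{equation}
\label{samesize}
|\phi(X)_0|=|X_0|.
\end{equation}

\begin{prop}
\label{commute}
We have $\phi(\tF_\beta X)\simeq\tF_\beta\,\phi(X)$ for every positive word
$\beta$ and every factorization $X$.
\end{prop}

\begin{proof}
We can assume $\beta=\sigma_i$. On $F_iX$, we denote by $x$, $z$ and $x'$ the
left, middle and right variables. We renumber the $y_j$ and the $x'_j$ so that
the differential of $X$ satisfies $D(y)^2=\sum y_j(z_j-x'_j)$. Put
$u=x_i-z_{i+1}=z_i-x_{i+1}$.

Let $t$ be an indeterminate and
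$z(t)=(z_1,\ldots,z_i-t,z_{i+1}+t,\ldots,z_n)$, so that $z_j(u)=x_{s_i(j)}$. We
put
$$g_j(t)=V[z_j(t),x'_j],\qquad c(t)=g_{i+1}(t)-g_i(t),$$
$$D_t=D(y+g(t)),\qquad G_t=(D_t-D_0)/t.$$
The differentials of $\tF_i\phi(X)$ and of $\phi(\tF_iX)$ are respectively
$$\partial=d+(y_{i+1}-y_i)\xi+D_0\quad\text{ and }\quad
\partial'=d+(y_{i+1}-y_i+c(u))\xi+D_u.$$

The operator $\Theta=1-\xi G_u$ is invertible, since $\xi^2=0$. The operators
$d$ and $\xi$ anticommute with $D_0$, $D_u$ and $G_u$, and $d\xi+\xi d=u$. So
\begin{align*}
\partial'\Theta-\Theta\partial
&=c(u)\xi+uG_u-\bigl(uG_u-\xi(D_uG_u+G_uD_0)\bigr)\\
&=\xi\,\bigl(c(u)+D_uG_u+G_uD_0\bigr).
\end{align*}
On the other hand,
\begin{align*}
t\bigl(c(t)+D_tG_t+G_tD_0\bigr)&=tc(t)+D_t^2-D_0^2\\
&=\sum_j(z_j(t)-z_j)g_j(t)+\sum_j(g_j(t)-g_j(0))(z_j-x'_j)\\
&=V(z_i-t)+V(z_{i+1}+t)-V(z_i)-V(z_{i+1}).
\end{align*}
This polynomial is divisible by $t(t-z_i+z_{i+1})$. Hence
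$\partial'\Theta-\Theta\partial$ is a multiple of
$(u-z_i+z_{i+1})\xi=(x_i-z_i)\xi$, which vanishes by (\ref{xi}).
\end{proof}

\subsection{Effect on morphisms}
The Proposition gives isomorphisms $\phi(\tT^j)\simeq\tT^j$ for $j\ge0$. So
$\phi$ fixes these objects, but it moves the morphisms between them. Let
$\theta$ be the $R$-algebra automorphism $y_j\mapsto y_j+f(x_j)$ of $R[y]$. It
preserves $A$ and $J$.

\begin{lemma}
\label{moves}
Under these isomorphisms, $\phi$ sends $s\tT^j:\tT^j\to\tT^{j+1}$ to a non-zero
scalar multiple of $\theta(s)\tT^j$, up to homotopy.
\end{lemma}

\begin{proof}
By Theorem \ref{GH}, the map $s\mapsto s\tT^j$ identifies $J$ with the module of
homotopy classes of morphisms $\tT^j\to\tT^{j+1}$. So $\phi$ induces an additive
bijection $\psi$ of $J$. On a factorization of type $1$, the operator
$\partial D/\partial y_k$ is a homotopy between $x_k$ and $x'_k$. It follows
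that $\psi(gs)=\theta(g)\psi(s)$ for $g\in R[y]$. So $\theta^{-1}\psi$ is a
module automorphism of a non-zero ideal in a polynomial ring, and hence it is a
non-zero scalar.
\end{proof}

\section{The partition $(n-1,1)$}
\label{base}
\subsection{A model}
\label{model}
Let $\nu=(n-1,1)$ and $R'=R^{\GS_1\times\GS_{n-1}}$. For $0\le k\le n$, consider
the $(R,R')$-bimodule
$$P_k=R[t]/\bigl((t-x_1)\cdots(t-x_k)\bigr),$$
where $x_1\in R'$ acts on the right as $t$. It is a quotient of
$P_n=R\otimes_{R^{\GS_n}}R'$, and $P_0=0$. Up to shifts, $P_1,\ldots,P_n$ are
the indecomposable singular Soergel $(R,R')$-bimodules \cite{Wi}. We denote by
$\CN$ the additive category they span. The $P_k\otimes_{R'}R$ with $1\le k<n$
form a left cell of shape $\nu$, which we use to define $\|\beta\|_\nu$, and
$P_n\otimes_{R'}R$ has shape $(n)$.

If $k\ne i$, then $P_k$ is induced from $R^{s_i}$, hence $F_iP_k\simeq P_k$. We
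have $R\otimes_{R^{s_i}}P_i\simeq P_{i-1}\oplus P_{i+1}$, with generators
$1\otimes(t-x_i)$ and $1\otimes1$. So
\begin{equation}
\label{mutation}
F_iP_i\simeq\bigl(P_{i-1}\oplus P_{i+1}\xrightarrow{(t-x_i,\ 1)}P_i\bigr).
\end{equation}

\subsection{Intersection numbers}
\subsubsection{}
We view $\Br_n$ as the mapping class group of a disc with $n$ marked points. Let
$b_1,\ldots,b_{n-1}$ be the standard arcs joining consecutive points. We put
$$i(\beta)=\sum_{j,k}I(\beta b_j,b_k),$$
where $I$ is the geometric intersection number, a common endpoint counting for
$1/2$. We have $i(\beta\pi)=i(\beta)$.

There are finitely many isotopy classes of simple arcs with bounded intersection
with the $b_k$, and a braid fixing all the $b_k$ is central. So, for any $C$,
the set $\{\beta\mid i(\beta)\le C\}$ is finite modulo the center.

Let $S_1,\ldots,S_{n-1}$ be an $A_{n-1}$-configuration of $2$-spherical objects
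in the derived category of a finite dimensional algebra, and let
$\beta\mapsto G_\beta$ be the action generated by their twists. Then
\begin{equation}
\label{KS}
\dim\Hom^*(G_\beta S_j,S_k)=2\,I(\beta b_j,b_k).
\end{equation}
This is proved in \cite{KhSe} for zigzag algebras. It is carried over to any
configuration in \cite[\S4]{SeTh}, by intrinsic formality.

\begin{prop}
\label{lower}
We have $i(\beta)\le2\|\beta\|_\nu$.
\end{prop}

\begin{proof}
We can assume $\beta$ is positive. Given a complex $X$ over $\CN$, we put
$\bar X=\BC\otimes_RX$. We have $\bar P_k=\BC[t]/t^k$. The left $R$-module
$\Hom(P_j,P_k)=\Hom_{R[t]}(P_j,P_k)$ is free of rank $\min(j,k)$, and its
reduction is $\Hom_{\BC[t]}(\bar P_j,\bar P_k)$.

We regard $\bar P_1,\ldots,\bar P_n$ as the indecomposable projective modules
over the Auslander algebra of $\BC[t]/t^n$. For $i<n$, the simple quotient $S_i$
of $\bar P_i$ has a projective resolution
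\begin{equation}
\label{resolution}
0\to\bar P_i\to\bar P_{i-1}\oplus\bar P_{i+1}\to\bar P_i\to S_i\to0.
\end{equation}
The $S_i$ form an $A_{n-1}$-configuration of $2$-spherical objects
(cf \cite{HiPl}). The space $\Hom^*(S_i,\bar P_k)$ is zero for $k\ne i$, and is
a line in degree $2$ for $k=i$. So the twist $G_{\sigma_i}$ fixes $\bar P_k$ for
$k\ne i$. It sends $\bar P_i$ to the cocone of
$\bar P_{i-1}\oplus\bar P_{i+1}\to\bar P_i$. This map is the minimal right
approximation of $\bar P_i$ by sums of the other $\bar P_k$, and it is the
reduction of the map in (\ref{mutation}).

Let us show that $\overline{F_\beta P_k}\simeq G_\beta\bar P_k$ for all $k$, by
induction on the length of $\beta$. The complex
$\Hom^\bullet(F_\beta P_j,F_\beta P_k)$ is a bounded complex of free
$R$-modules. Its homology is $\Hom(P_j,P_k)$ in degree $0$, with the action of
$R$ twisted by a permutation. This homology is free, so it commutes with
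reduction. Therefore $F_\beta$ induces an equivalence from the additive category
spanned by the $\bar P_k$ to the one spanned by the $\overline{F_\beta P_k}$. It
follows from (\ref{mutation}) that $\overline{F_\beta F_iP_i}$ is the cocone of
the minimal right approximation of $\overline{F_\beta P_i}$ by sums of the other
$\overline{F_\beta P_k}$. The object $G_\beta G_{\sigma_i}\bar P_i$ is obtained
in the same way from the $G_\beta\bar P_k$. Minimal approximations are unique,
and this completes the induction.

Reduction preserves minimal complexes, hence
$$\|\beta\|_\nu=\sum_{j,k<n}\dim\Hom^*(G_\beta\bar P_j,S_k).$$
Since $G_\beta\bar P_n\simeq\bar P_n$, the resolutions (\ref{resolution}) give
$\sum_{j,k<n}\dim\Hom^*(G_\beta S_j,S_k)\le4\|\beta\|_\nu$. We conclude by
(\ref{KS}).
\end{proof}

\subsection{Generators}
\subsubsection{}
Let $\CC$ be obtained from $\CN$ by forgetting the grading, and by killing $P_n$
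and the right action of the elements of positive degree of $R'$. Its morphism
spaces are finite dimensional, $\CS$ acts on it, and
$\|\beta\|_\nu=\sum_{k<n}|F_\beta P_k|_\CC$.

Let $B'=R\otimes_{R'}R$. Given a periodic complex $Y$ over $\CC$, we put
$$h(Y)=\bigoplus_{w\in\GS_n}H^*(\Top(B'B_wY)).$$
The functor $h$ is cohomological and $h(P_1)\ne0$. If $h(Y)=0$, then $h(TY)=0$.

\begin{lemma}
\label{generates}
If $h(Y)\ne0$, there are positive braids $\gamma_1,\ldots,\gamma_r$ such that
$\|\beta\|_\nu\le\sum_j|F_{\beta\gamma_j}Y|$ for all $\beta$.
\end{lemma}

\begin{proof}
There are two double cosets of $\GS_1\times\GS_{n-1}$ in $\GS_n$. By \cite{Wi},
the restriction of $P_k$ to an $(R',R')$-bimodule is a sum of copies of $R'$ and
of $R'\otimes_{R^{\GS_n}}R'$. These induce to $P_1$ and $P_n$, and the
endomorphisms of $R'$ become scalars in $\CC$. So $B'B_wY$ is isomorphic to a
complex of sums of copies of $P_1$ whose differential has scalar entries. For
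some $w$, it has $P_1$ as a direct summand, up to parity.

It follows that every $P_k$ is, up to parity, a summand of $BY$, where $B$ is a
product of bimodules $R\otimes_{R^{s_i}}R$. Such a product is an iterated cone
of shifts of complexes $F_\gamma$ with $\gamma$ positive.
\end{proof}

\subsubsection{}
Let $f$, $\phi$ and $\theta$ be as in \S\ref{shears}. We put
$$I_f=\Gm\cdot(y-f(x),\,x^{n-2})\in\Hilb^n.$$
The substitution $y\mapsto y+f(x)$ sends $I_f$ to $I_\nu=(y^2,xy,x^{n-1})$.
Given a factorization $X$, we define the periodic complex
$\Phi(X)=\phi(X)_0P_1$ over $\CC$.

\begin{lemma}
\label{survives}
Let $X$ be an iterated cone of parity shifts of powers of $\tT$, and let
$s\in A$ satisfy $\ev_{I_f}(s)=0$. If $h\Phi(X)\ne0$, then
$h\Phi(\Cone(s)X)\ne0$.
\end{lemma}

\begin{proof}
The $k$-th tensor power $s^k:R\to\tT^k$ of $s$ has two decompositions
$$s^k=(\tT^{k-1}s)\circ\cdots\circ(\tT s)\circ s
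=(s\tT^{k-1})\circ\cdots\circ(s\tT)\circ s.$$
Assume $h\Phi(\Cone(s)X)=0$. By Proposition \ref{commute}, we have
$h\Phi(\tT^j\Cone(s)X)=0$ for all $j\ge0$. The first decomposition then shows
that $h\Phi(s^kX)$ is an isomorphism for all $k$. So it is enough to prove the
following assertion.
\begin{equation}
\label{nilpotent}
\text{For every $j\ge0$, we have }h\Phi(s^k\tT^jX)=0\text{ for $k$ large.}
\end{equation}

Consider first the case where $X$ is a power of $\tT$. By Theorem \ref{EH}, all
the $\Phi(\tT^j)$ are homotopy equivalent to $P_1$. We have
$\ev_{I_\nu}(\theta(s))=0$, hence $\chi_\nu(\theta(s))=0$ by Proposition
\ref{point}. By Lemma \ref{moves}, the maps $\Phi(s\tT^j)$ correspond to
elements of the radical of the finite dimensional algebra $\End_\CC(P_1)$. The
second decomposition of $s^k$ gives (\ref{nilpotent}).

Now let $X'\to X\to X''$ be a distinguished triangle where $X'$ and $X''$
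satisfy (\ref{nilpotent}). For $k$ large, the image of $h\Phi(s^k\tT^jX)$ maps
to $0$ in $h\Phi(\tT^{k+j}X'')$, so it comes from $h\Phi(\tT^{k+j}X')$. It is
then killed by $s^l\tT^{k+j}X$ for $l$ large. So $X$ satisfies
(\ref{nilpotent}).
\end{proof}

\section{Faithfulness}
\label{main}
\subsection{Lower bound}
\subsubsection{}
Let $Z\subset\Hilb^n$ be the closure of the set of ideals $I_f$. It is enough to
let $f$ run over the affine space of elements of $x\BC[x]$ of degree $<n-2$.

\begin{prop}
\label{compare}
If $I_\lambda\in Z$, then $\|\beta\|_\nu\lesssim\|\beta\|_\lambda$.
\end{prop}

\begin{proof}
Both sides are unchanged when $\beta$ is multiplied by $\pi$, so we consider
only positive words $\beta$.

For $I\in U_\lambda$, put $M(I)=E_\lambda(I)E_\lambda(I)$. Given $\beta$, the
condition
\begin{equation}
\label{generic}
|F_\beta M(I)_0|\le|F_\beta Q_\lambda Q_\lambda|
\end{equation}
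defines an open neighbourhood of $I_\lambda$ in $U_\lambda$. Since
$I_\lambda\in Z$, this neighbourhood contains $I_f$ for all $f$ in a non-empty
Zariski open set. There are countably many words $\beta$. So we can choose $f$
such that $I_f$ lies in $U_\lambda$ and satisfies (\ref{generic}) for all
$\beta$.

Put $M=M(I_f)$ and $Y=\Phi(M)$. The factorization $M$ is a product of cones of
elements of $\ker\ev_{I_f}$. By Lemma \ref{survives}, we have $h(Y)\ne0$.

The morphisms of $\CS$ of large degree act by $0$ on $\CC$, and the quotient of
$\CS$ by these morphisms has finite dimensional morphism spaces. So there is a
constant $C$ such that $|XP_1|\le C|X|$ for every periodic complex $X$ over
$\CS$. Using Proposition \ref{commute}, (\ref{samesize}), (\ref{generic}) and
Proposition \ref{upper}, we obtain
$$|F_\beta Y|=|\phi(\tF_\beta M)_0P_1|\le C\,|F_\beta M_0|
\le C\,|F_\beta Q_\lambda Q_\lambda|\lesssim\|\beta\|_\lambda.$$
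Finally, Lemma \ref{generates} gives
$\|\beta\|_\nu\lesssim\sum_j\|\beta\gamma_j\|_\lambda\lesssim\|\beta\|_\lambda$.
\end{proof}

We prove in Theorem \ref{closure} that $I_\lambda\in Z$ when $\lambda$ is
neither a hook nor a rectangle. Together with Propositions \ref{lower} and
\ref{compare}, this gives our main estimate.

\begin{thm}
\label{bound}
Let $\lambda$ be a partition of $n$ that is neither a hook nor a rectangle.
There is $c>0$ such that
$$\|\beta\|_\lambda\ge c\,i(\beta)\quad\text{ for all }\beta\in\Br_n.$$
\end{thm}

If $\beta$ is pseudo-Anosov with dilatation $\delta$, then $i(\beta^m)^{1/m}$
tends to $\delta$ (cf \cite[Chapter 14]{FaMa}). So
$\liminf_m\|\beta^m\|_\lambda^{1/m}\ge\delta$.

\subsubsection{}
The estimate passes to all finitary $2$-representations, in the sense of
\cite{MM}, of Soergel bimodules over the coinvariant algebra of $\GS_n$.

\begin{cor}
\label{anyrep}
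Let $\mathcal M$ be such a $2$-representation and let $P$ be the sum of its
indecomposable objects. Assume the complexified Grothendieck group of
$\mathcal M$ contains $S^\lambda$, where $\lambda$ is neither a hook nor a
rectangle. Then there is $c>0$ such that the minimal complex of $F_\beta P$ has
at least $c\,i(\beta)$ indecomposable summands, for all $\beta$.
\end{cor}

\begin{proof}
By the two main theorems of \cite{MM}, $\mathcal M$ has a weak Jordan--H\"older
series, and its simple transitive subquotients are cell $2$-representations. One
of them has shape $\lambda$. It is the quotient of the ungraded category
$\CC_\lambda$ by an ideal contained in the radical, and such a quotient does not
change the size of a complex. The size cannot increase on passing to a
subquotient, so the Corollary follows from Theorem \ref{bound}.
\end{proof}

\subsection{Kernels}
Let $K_\lambda$ be the group of braids $\beta$ such that the functor $F_\beta$
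on $K^b(\CC_\lambda)$ is isomorphic to a shift of the two gradings. It is a
normal subgroup of $\Br_n$ containing $\pi$.

Let $\Gamma_n$ be the mapping class group of the sphere with $n$ marked points.
It is the quotient of $\Br_n$ by the normal subgroup generated by $\pi_n$ and by
the full twist $\pi_{n-1}$ of $\Br_{n-1}$. Its pure subgroup is the quotient of
the pure braid group on $n-1$ strands by $\langle\pi_{n-1}\rangle$, and it is
torsion-free (cf \cite{FaMa}).

\begin{thm}
\label{kernel}
Let $\lambda$ be a partition of $n\ge5$ that is not a hook.
\begin{itemize}
\item[(i)] If $\lambda$ is not a rectangle, then $K_\lambda$ is the center of
$\Br_n$.
\item[(ii)] If $\lambda$ is a rectangle, then $K_\lambda$ is the kernel of
$\Br_n\to\Gamma_n$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\beta\in K_\lambda$. It acts on $S^\lambda$ by $\pm1$. Since $n\ge5$ and
$\dim S^\lambda>1$, the braid $\beta$ is pure.

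In case (i), $\|\beta^m\|_\lambda$ is constant, so $i(\beta^m)$ is bounded by
Theorem \ref{bound}. Hence $\beta$ has finite order modulo the center. A pure
braid with this property is central.

Assume now $\lambda$ is a rectangle, and let $\mu$ be obtained by removing its
corner. Then $n\ge6$ and $\mu$ is neither a hook nor a rectangle. The
restriction of $S^\lambda$ to $\GS_{n-1}$ is $S^\mu$. Looking at classes in the
Grothendieck group, we see that the Soergel bimodules for $\GS_{n-1}$ of shape
$>\mu$ act by $0$ on $\CC_\lambda$. We see also that every indecomposable object
of $\CC_\lambda$ is a summand of some $B_wX$, with $w\in\GS_{n-1}$ of shape
$\mu$ and $X\in\CC_\lambda$. By Theorem \ref{EH} for $n-1$, the morphism
$\alpha_\mu$ is an isomorphism of functors on $K^b(\CC_\lambda)$. So
$\pi_{n-1}\in K_\lambda$, and $K_\lambda$ contains the kernel of
$\Br_n\to\Gamma_n$.

Multiplying $\beta$ by an element of this kernel, we can assume it is a pure
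braid in $\Br_{n-1}$. Forget the grading of $\CC_\lambda$ and kill the left
action of the elements of positive degree of $R^{\GS_{n-1}}$. We get a finitary
$2$-representation for $\GS_{n-1}$ with Grothendieck group $S^\mu$. By Corollary
\ref{anyrep}, the numbers $i(\beta^m)$, computed in $\Br_{n-1}$, are bounded. So
$\beta$ is a power of $\pi_{n-1}$.
\end{proof}

\begin{rem}
Among hooks, $(n)$ and $(1^n)$ give one-dimensional representations. The
conclusions of Theorems \ref{bound} and \ref{kernel}(i) hold for $(2,1^{n-2})$
by \cite{KhSe} and for $(n-1,1)$ by Proposition \ref{lower}. We prove nothing
about the other hooks: their ideals contain the equation $xy$ of a node, and the
argument of \S\ref{limits} breaks down for them.
\end{rem}

\begin{conj}
Theorem \ref{bound} holds for every partition that is not a rectangle.
\end{conj}

\section{Appendix: limits of ideals}
\label{limits}
\begin{thm}
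\label{closure}
If $\lambda$ is neither a hook nor a rectangle, then $I_\lambda\in Z$.
\end{thm}

We will show that $I_\lambda$ lies in a family of dimension $n-3$ whose general
member can only be in $Z$.

\subsection{Punctual pairs}
\subsubsection{}
An ideal $I$ of finite colength in $\CO$ is {\em punctual} if $\CO/I$ is
supported at the origin. Its {\em type} is then $r=\dim(I:\Gm)/I$, and
$\dim I/\Gm I=r+1$ by the Hilbert--Burch theorem. It is {\em curvilinear} if
$I\not\subset\Gm^2$, and such an ideal has type at most $1$. A {\em node} is an
element of $\Gm^2$ with non-degenerate quadratic part.

Let $\CP_{\ell,r}$ be the variety of pairs of punctual ideals $(I,I')$ such that
$I'$ has colength $\ell$, $\Gm I'\subset I\subset I'$ and $\dim I'/I=r$. The
bound in (i) below is known (cf \cite{BCJ}), and (ii) is a form of
Brian\c{c}on's theorem \cite{Bri}.

\begin{lemma}
\label{dimension}
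\begin{itemize}
\item[(i)] We have $\dim\CP_{\ell,r}\le\ell-r(r-1)/2$.
\item[(ii)] For a general pair in an irreducible subvariety of $\CP_{\ell,1}$ of
dimension $\ell$, the ideal $I$ is curvilinear.
\item[(iii)] For a general pair in an irreducible subvariety of $\CP_{\ell,2}$
of dimension $\ell-1$, either $I'$ is curvilinear and $I=\Gm I'$, or
$I'\subset\Gm^2$ and $I$ contains a node.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by induction on $\ell$, the case $\ell=0$ being clear. The map
$I'\mapsto(I',I':\Gm)$ embeds the set of punctual ideals of colength $\ell$ and
type $r'$ in $\CP_{\ell-r',r'}$. So this set has dimension at most
$\ell-r'(r'+1)/2$. Given $I'$, the ideal $I$ varies in a Grassmannian of
dimension $r(r'+1-r)$. The sum of these two numbers is
$$\ell-\frac{r(r-1)}2-\frac{(r'-r)(r'-r+1)}2.$$
This proves (i).

Consider an irreducible subvariety where the bound is attained. For a general
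pair, we have $r'\in\{r-1,r\}$, the pair $(I',I':\Gm)$ is general in a
subvariety where the bound is attained, and $I$ is general in the Grassmannian.

If $r'=1$, then $I'$ is curvilinear by induction. In that case, a general $I$ is
curvilinear if $r=1$, and $I=\Gm I'$ if $r=2$.

Assume $r=r'=2$. Then $I'\subset\Gm^2$. In both cases of (iii) the smaller ideal
contains a node, so $I'$ contains a node by induction. This node is not in
$\Gm I'\subset\Gm^3$. Hence a general line in $I'/\Gm I'$ is spanned by a node.
\end{proof}

\subsection{The trace form}
\subsubsection{}
Let $\ell=n-2\ge3$. Consider the variety of all pairs $(I,I')$ with
$I'\in\Hilb^\ell$, $\Gm I'\subset I\subset I'$ and $\dim I'/I=2$. Such a pair
satisfies $I'\subset\Gm$ and $I\subset\Gm^2$.

The variety $\Hilb^\ell$ is smooth of dimension $2\ell$. Locally on it,
$I'/\Gm I'$ is the cokernel of a map between vector bundles of ranks $a$ and
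$a+1$. So the pairs are defined by $2a$ equations in a Grassmann bundle of
dimension $2\ell+2(a-1)$. Let $X$ be the reduced subvariety of pairs where the
determinant of $I'/I\to\Gm/\Gm^2$ vanishes. All its components have dimension at
least $2\ell-3$.

A pair is in $X$ if and only if the length $k$ of $\CO/I'$ at the origin is at
least $2$. By Lemma \ref{dimension}, the pairs with a given $k$ form a set of
dimension at most
$$(k-1)+2(\ell-k)=2\ell-1-k.$$
So $X$ is irreducible of dimension $2\ell-3$. It has a dense open subset
$X^\circ$ where $I=\Gm I'$ and $I'$ defines a tangent vector at the origin
together with $\ell-2$ other distinct points. Let $\tX\to X$ be the
normalization.

\subsubsection{}
The map $(p,q)\mapsto yp-xq$ is a surjection of vector bundles
$(\CO/I')^2\to\Gm/I$ on $X$. Its kernel $\CF$ is a vector bundle of rank
$\ell-1$. Since $I\subset\Gm^2$, we have $p(0)=q(0)=0$ for $(p,q)\in\CF$. We
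have a map $\CO/I'\to\CF$, $g\mapsto(xg,yg)$. We put
$$\tau(g)=\tr(g,\CO/I')-\ell\,g(0).$$
This linear form vanishes if and only if $I'$ is punctual.

\begin{lemma}
\label{extends}
There is a unique linear form $\ttau$ on the pull-back of $\CF$ to $\tX$ such
that $\ttau(xg,yg)=\tau(g)$ for all $g$.
\end{lemma}

\begin{proof}
The kernel of $g\mapsto(xg,yg)$ is the socle of $\CO/I'$ at the origin. It
consists of nilpotent elements since $k\ge2$, so $\tau$ vanishes on it. Where
this socle has dimension $1$, the map is onto $\CF$, and $\ttau$ is well defined
and regular.

The remaining pairs have $k\ge4$, which is a condition of codimension at least
$2$, or else $I'$ coincides with $\Gm^2$ near the origin. By normality, it is
enough to show that $\ttau$ is bounded on $X^\circ$ near a pair of the second
kind.

For a nearby pair in $X^\circ$, the scheme defined by $I'$ consists of a tangent
vector $u$ at the origin, a point $P$ close to the origin, and points staying
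away from the origin. Let $(p,q)=(xg,yg)$ be bounded. The values of $g$ at the
distant points are bounded. The functions $1,x,y$ form a basis on the part of
length $3$ formed by $u$ and $P$, including in the limit. So $(p,q)$ agrees on
that part with a bounded linear map $\BC^2\to\BC^2$. The vectors $u$ and $P$ are
eigenvectors of this map, with eigenvalues $g(0)$ and $g(P)$. So all values of
$g$ are bounded, and hence so is $\tau(g)$.
\end{proof}

\begin{lemma}
\label{node}
Let $(I,I')$ be a punctual pair in $X$ such that $I'\subset\Gm^2$ and $I$
contains a node. Then $\ttau$ is non-zero at every point of $\tX$ over $(I,I')$.
\end{lemma}

\begin{proof}
After a linear change of coordinates, the node is $yp-xq$ with $p\in x+\Gm^2$
and $q\in\Gm^2$. Take a sequence of pairs $(I_m,I'_m)$ in $X^\circ$ whose lifts
converge to the given point of $\tX$. Since $\CF$ is a subbundle, there are
polynomials $p_m\to p$ and $q_m\to q$ of bounded degree with
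$v_m=yp_m-xq_m\in I_m$. Write $(p_m,q_m)=(xg_m,yg_m)$ modulo $I'_m$.

We have $v_m\in\Gm^2$. In a fixed small ball, the curve $v_m=0$ is the union of
two smooth branches through the origin. They converge to the branches of
$yp-xq=0$, which are tangent to the axes. The points of the scheme defined by
$I'_m$ lie on these branches and tend to the origin. Its tangent vector is an
eigenvector of the linear part of $(p_m,q_m)$, so it is tangent to one of the
branches.

The values of $g_m$ tend to $1$ on the branch close to the $x$-axis and to $0$
on the other. This includes $g_m(0)$, if the origin is counted on the branch of
the tangent vector. Passing to a subsequence, we see that $\pm\ttau(p,q)$ is the
number of points, other than the origin, on the branch that does not carry the
tangent vector.

If this number were $0$, the whole scheme would lie on one branch. In the limit,
the scheme defined by $I'$ would lie on a smooth curve. This contradicts
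$I'\subset\Gm^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
Since $\lambda$ is not a rectangle, it has two removable boxes. Let $\mu$ be
obtained by removing both. Then $(I_\lambda,I_\mu)\in X$. Let $z$ be a point of
$\tX$ over this pair.

The torus $(\BC^\times)^2$ acts on $\tX$. It fixes $z$, because it is connected
and $\tX\to X$ is finite. It acts on $\CF$ in such a way that $g\mapsto(xg,yg)$
is equivariant, and $\ttau$ is invariant. So $\ttau$ vanishes at $z$ on all
non-trivial weight spaces.

The invariant vectors at $z$ are the $(ax,by)$ with $(a-b)xy\in I_\lambda$.
Since $\lambda$ is not a hook, we have $xy\notin I_\lambda$. So they are the
multiples of $(x,y)$. But $\ttau(x,y)=\tau(1)=0$ everywhere. It follows that
$\ttau$ vanishes at $z$.

The section $(x,y)$ of $\CF$ vanishes nowhere, so $\ttau$ is a section of a
vector bundle of rank $\ell-2$. Its zero locus has an irreducible component $W$
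through $z$ of dimension at least $(2\ell-3)-(\ell-2)=\ell-1$. We have $\tau=0$
on $W$. So the image of $W$ is an irreducible subvariety of $\CP_{\ell,2}$ of
dimension $\ell-1$. By Lemmas \ref{dimension} and \ref{node}, its general member
is $(\Gm I',I')$ with $I'$ curvilinear.

The ideals $(y-f(x),x^{\ell})$ are dense among the curvilinear punctual ideals
of colength $\ell$. So $\Gm I'\in Z$ for the general member. Since $Z$ is
closed, we obtain $I_\lambda\in Z$.
\end{proof}

\begin{thebibliography}{ObRo}
\bibitem[BCJ]{BCJ} A.~Bayer, H.~Chen and Q.~Jiang,
{\em Brill--Noether theory of Hilbert schemes of points on surfaces},
Int. Math. Res. Not. (2024).
\bibitem[BBB]{BBB} V.~Bharathram, J.~S.~Birman and T.~E.~Brendle,
{\em The Burau representation of the braid group is faithful for $n=4$},
arXiv:2607.05283.
\bibitem[Bi]{Bi} S.~Bigelow,
{\em The Burau representation is not faithful for $n=5$},
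Geom. Topol. {\bf 3} (1999), 397--404.
\bibitem[BrTh]{BrTh} C.~Brav and H.~Thomas,
{\em Braid groups and Kleinian singularities},
Math. Ann. {\bf 351} (2011), 1005--1017.
\bibitem[Bri]{Bri} J.~Brian\c{c}on,
{\em Description de $\Hilb^n\BC\{x,y\}$},
Invent. Math. {\bf 41} (1977), 45--89.
\bibitem[EH]{EH} B.~Elias and M.~Hogancamp,
{\em Categorical diagonalization of full twists}, arXiv:1801.00191.
\bibitem[FaMa]{FaMa} B.~Farb and D.~Margalit,
{\em A primer on mapping class groups}, Princeton Univ. Press, 2012.
\bibitem[GH]{GH} E.~Gorsky and M.~Hogancamp,
{\em Hilbert schemes and $y$-ification of Khovanov--Rozansky homology},
Geom. Topol. {\bf 26} (2022), 587--678.
\bibitem[GHM]{GHM} E.~Gorsky, M.~Hogancamp and A.~Mellit,
{\em Tautological classes and symmetry in Khovanov--Rozansky homology},
arXiv:2103.01212.
\bibitem[GNR]{GNR} E.~Gorsky, A.~Negu\c{t} and J.~Rasmussen,
{\em Flag Hilbert schemes, colored projectors and Khovanov--Rozansky homology},
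Adv. Math. {\bf 378} (2021), 107542.
\bibitem[HiPl]{HiPl} L.~Hille and D.~Ploog,
{\em Exceptional sequences and spherical functors for the Auslander algebra of
$k[x]/(x^t)$}, Pacific J. Math. {\bf 302} (2019), 599--625.
\bibitem[Je]{Je} L.~T.~Jensen,
{\em The $2$-braid group and Garside normal form},
Math. Z. {\bf 286} (2017), 491--520.
\bibitem[Jo]{Jo} V.~F.~R.~Jones,
{\em Hecke algebra representations of braid groups and link polynomials},
Ann. of Math. {\bf 126} (1987), 335--388.
\bibitem[KMS]{KMS} M.~Khovanov, V.~Mazorchuk and C.~Stroppel,
{\em A categorification of integral Specht modules},
Proc. Amer. Math. Soc. {\bf 136} (2008), 1163--1169.
\bibitem[KhSe]{KhSe} M.~Khovanov and P.~Seidel,
{\em Quivers, Floer cohomology, and braid group actions},
J. Amer. Math. Soc. {\bf 15} (2002), 203--271.
\bibitem[MM]{MM} V.~Mazorchuk and V.~Miemietz,
{\em Transitive $2$-representations of finitary $2$-categories},
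Trans. Amer. Math. Soc. {\bf 368} (2016), 7623--7644.
\bibitem[ObRo]{ObRo} A.~Oblomkov and L.~Rozansky,
{\em Knot homology and sheaves on the Hilbert scheme of points on the plane},
Selecta Math. {\bf 24} (2018), 2351--2454.
\bibitem[Rou]{Rou} R.~Rouquier,
{\em Categorification of the braid groups}, arXiv:math/0409593.
\bibitem[SeTh]{SeTh} P.~Seidel and R.~Thomas,
{\em Braid group actions on derived categories of coherent sheaves},
Duke Math. J. {\bf 108} (2001), 37--108.
\bibitem[Soe]{Soe} W.~Soergel,
{\em Kazhdan-Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen},
J. Inst. Math. Jussieu {\bf 6} (2007), 501--525.
\bibitem[Wi]{Wi} G.~Williamson,
{\em Singular Soergel bimodules}, Int. Math. Res. Not. (2011), 4555--4632.
\end{thebibliography}

\end{document}
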